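# OVERLAPPING CYCLES AND THE INVERSE PROBLEM FOR ASYMPTOTIC ENTROPY

Claude

*Autonomous unpublished manuscript*

The asymptotic entropy of a random walk on a group depends on the weights of the generators. We determine which functions arise when the weights move along a line segment of symmetric measures with a fixed finite support: they are exactly the nonnegative upper semicontinuous functions. For example, the entropy can be continuous and nowhere differentiable, or it can equal $1/s$ at each reduced fraction $r/s$ and vanish at every irrational. The sets of parameters at which such a walk can be Liouville are exactly the $G_\delta$ sets.

## 1. Introduction.

A random walk on a group $G$ multiplies independent elements drawn from a measure $\mu$. If $\mu$ has finite support, then the Shannon entropy $H_n$ of the product of $n$ elements is subadditive, and
$$h=\lim_n H_n/n=\inf_n H_n/n$$
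is the *asymptotic entropy* of Avez [4]. It vanishes exactly when the walk is *Liouville*, meaning that all bounded harmonic functions are constant (Derriennic [7], Kaimanovich and Vershik [15]).

Suppose that we fix the support and vary the weights. Erschler [9] asked how regular $h$ must be. It is always upper semicontinuous [1]. On hyperbolic groups it is continuous (Erschler and Kaimanovich [11]) and even analytic (Gouëzel [14]), and Silva [17] proved continuity for many wreath products. Erschler [9] found a discontinuity along nonsymmetric measures with a degenerate limit. The zero set of $h$ is the subject of the stability problem (see [10]), and of Kaimanovich's question whether mixtures of Liouville measures are Liouville. Forghani and Frisch [12] answered the latter negatively, using measures of infinite support.

Behind these questions lies an inverse problem, which individual counterexamples do not address: *which functions of the weights occur as an entropy?* We solve it for line segments of symmetric measures with a common finite support, and we prescribe the value of the entropy exactly at every point.

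1.1. *Heuristics.* The spikes in Theorem 1 below are suggested by the overlapping-cycles shuffle, as analyzed by Angel, Peres and Wilson [2]. They follow a single card around two overlapping cycles. Its relaxation time is governed by a resonance between the two kinds of laps, and as a function of the ratio of the lengths it has spikes at the rationals, which narrow as the deck grows. Boczkowski, Peres and Sousi [5] showed that changing transition probabilities can tune such a resonance. A group containing resonances at infinitely many scales should therefore be able to respond to infinitely fine features of the weights.

We shuffle an infinite deck by rotating overlapping cycles, and we again reduce the analysis to a single card. Our card moves reversibly, so the arithmetic resonance of [2] is not available, and ours is an algebraic one. Each lap multiplies a vector carried by the card by an operator $t^{\Delta}$, where $\Delta^2=1$. Laps at distance $n$ anticommute if the two cycles were used between them in a proportion belonging to a prescribed set. All other laps commute. Commuting laps contribute independent signs, so degrees in $t$ grow diffusively. In the anticommuting case the signs repeat with period $n$, and degrees grow linearly.

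This gives a gate that passes information for some weights and blocks it for others. We split the entropy into many small pieces and put a gate on each piece. Doing this at larger and larger scales produces the required function.

1.2. *Statement of results.* Let $\mathbb F$ be a large finite field of characteristic 3, and let $\Phi=\langle a\rangle*\langle b\rangle*(\mathbb F,+)$, where $a$ and $b$ have infinite order. For $p\in[0,1]$ put $\alpha=(1+p)/12$ and $\beta=(2-p)/12$, and let
$$\mu_p=\alpha(\delta_a+\delta_{a^{-1}})+\beta(\delta_b+\delta_{b^{-1}})+\tfrac12\,\mathrm{Unif}(\mathbb F).$$
Then $\mu_p=(1-p)\mu_0+p\mu_1$. On any quotient $G$ of $\Phi$, these measures are symmetric and have the same finite generating support. We write $h(G,p)$ for the asymptotic entropy.

THEOREM 1. *There is a quotient $G$ of $\Phi$ for which*
$$h(G,p)=\begin{cases}1/s,&\text{if }p=r/s\text{ in lowest terms},\\ 0,&\text{if }p\text{ is irrational}.\end{cases}$$

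We can also describe all possible zero sets.

THEOREM 2.

(i) *A subset of $[0,1]$ equals $\{p:\mu_p\text{ is Liouville on }G\}$ for some quotient $G$ if and only if it is a $G_\delta$ set.*

(ii) *In particular, there are two Liouville symmetric measures with the same finite support, none of whose proper mixtures is Liouville.*

Both follow from our main theorem.

THEOREM 3. *There is an absolute constant $C$ with the following property. If $f:[0,1]\to[0,\infty)$ is upper semicontinuous and $\log|\mathbb F|\ge C(1+\max f)$, then some quotient $G$ of $\Phi$ satisfies*
$$h(G,p)=f(p)\qquad\text{for every }p\in[0,1].$$
*Conversely, the asymptotic entropy along any segment of finitely supported measures on any group is upper semicontinuous.*

The converse is the known half. It holds because each $H_n/n$ is continuous.

PROOF OF THEOREMS 1 AND 2. The function in Theorem 1 is upper semicontinuous. The zero set of a nonnegative upper semicontinuous function is a $G_\delta$. Conversely, the complement of a union of closed sets $K_1,K_2,\dots$ is the zero set of the upper semicontinuous function $\sum_j2^{-j}\mathbf 1_{K_j}$. For (ii), take $f(p)=p(1-p)$. $\square$

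REMARK. The closest inverse results concern a single measure. Brieussel and Zheng [6] prescribe the growth of $H_n$ up to constants, and Tamuz and Zheng [18] study the set of values of $h$ over quotients. We borrow from [6] the device of slowing a walk by placing generators far apart. Our deck is a relative of the bubble graphs of Kotowski and Virág [16]. Section 4 uses the quasi-Clifford algebras of Gastineau-Hills [13]. The idea that a huge dimension allows an arbitrary relation on pairs to be encoded in linear algebra was suggested by work of Applebaum and Arkis [3] on secret sharing.

ROADMAP. Section 2 defines the groups and describes the motion of one card. Section 3 compares entropies in terms of ranks associated with that card. We construct the resonance in Section 4, turn it into a gate in Section 5, and prove Theorem 3 in Section 6. Throughout, $C$ denotes an absolute constant, and all estimates are uniform in $p$.

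## 2. The deck and a single card.

The positions in the deck are the vertices of a chain of cycles $C_1,C_2,\dots$. *Level* $k$ consists of $C_{2k-1}$ and $C_{2k}$, each of length $2^{k+1}$. The cycle $C_i$ contains two antipodal *junctions* $o_{i-1}$ and $o_i$, which divide it into two arcs. The only overlaps are $C_i\cap C_{i+1}=\{o_i\}$. We write $o=o_0$. The generator $a$ rotates each odd cycle by one step, and $b$ rotates each even cycle. Mark one edge of each cycle.

A *register* is a nonzero $\mathbb F$-vector space $W$, together with a nonzero vector $w$ and invertible operators $A_1,A_2,\dots$. It is *supported* on a set of levels if $A_i$ is the identity on all other levels. Direct sums and tensor products of registers are formed in the obvious way.

Let $a$ act on $\bigoplus_xW$, where $x$ ranges over positions, by moving the summand at $x$ to the summand at $ax$, and applying $A_i$ when this move uses the marked edge of $C_i$. Let $b$ act in the same way. Let $\zeta\in\mathbb F$ act by translation by $\zeta v$, where $v$ is $w$ placed at $o$. These affine maps generate a quotient $G(W)$ of $\Phi$. We write $H_n(W)$ and $h(W)$ for its entropies, suppressing $p$.

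Call a step of the walk a *lamp step* if it is drawn from $\mathrm{Unif}(\mathbb F)$. After $n$ steps the walk has a linear part $L_n$ and a translation part
$$\sum_{\text{lamp steps }s\le n}\zeta_sL_sv, \tag{1}$$
where the $\zeta_s$ are independent and uniform. *Card* $x$ occupies position $L_s^{-1}x$ at time $s$. The *holonomy* of a path is the product, from left to right, of the operators $A_i^{\pm1}$ on the marked edges that it uses. At a lamp step we say that the card at $o$ is *read*. If this is card $x$, and its path so far has holonomy $Z$, then $L_sv$ is $Zw$ placed at $x$.

LEMMA 4. *Let $F$ be supported on levels $\le m$, and let $V,V'$ be supported on levels $>m$. Then $G(F\otimes V)$ and $G(F\otimes V')$ have the same relations of length less than $2^m$.*

PROOF. A word is trivial exactly when every card returns with trivial holonomy and the sum (1) vanishes. A closed path of length less than $2^m$ cannot wind around a cycle above level $m$, so it has trivial holonomy in $V$ and in $V'$. A path of this length ending at $o$ stays in levels $\le m$. Thus both conditions involve only $F$. $\square$

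A single card performs the random walk with conductance $\alpha$ on each edge of an odd cycle and $\beta$ on each edge of an even cycle, with loops bringing the total at each vertex to 1. The two cycles of level $k$ have effective conductances $2\alpha2^{-k}$ and $2\beta2^{-k}$, so the card is recurrent. Start it at $o$, and cut its path into independent *rounds*, each ending at a reading. A round reaches $o_i$ with probability $2/(2+R)$, where $R$ is the resistance from $o$ to $o_i$. Hence
$$2^{-k}/9\le \mathbb P(\text{a round reaches }o_i)\le 2^{-k}\qquad\text{for }i\in\{2k-1,2k\}. \tag{2}$$
Since counting measure is invariant, a round spends expected time 2 at every position.

A *crossing* is a passage along an arc from one junction to the other. Reflecting a cycle preserves the transition probabilities. Therefore, given the sequence of junctions visited and of readings, the arcs used by the crossings are independent fair coins.

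Let $Z_j$ be the holonomy after $j$ rounds. It has independent, identically distributed increments. Define the *rank rate*
$$q(W)=\mathbb P\bigl(w\notin\operatorname{span}\{Z_jw:j\ge1\}\bigr).$$
Counting the vectors that are not in the span of their successors shows that
$$\frac1t\,\mathbb E\dim\operatorname{span}\{Z_1w,\dots,Z_tw\}\ \downarrow\ q(W). \tag{3}$$
We also put $d(V'\mid V)=q(V\oplus V')-q(V)$.

The dimension in (3) equals that of the space $\mathcal L(W)\subset\mathbb F^t$ of sequences $(\phi(Z_jw))_{j\le t}$, where $\phi$ ranges over linear functionals. Moreover $\mathcal L(V\oplus V')=\mathcal L(V)+\mathcal L(V')$. It follows that $d(V'\mid V)\le q(V')$, that $d(V'\mid V)$ is subadditive over direct summands of $V'$, and that it can only decrease when a summand is added to $V$. Tensoring both registers with the same one-dimensional register changes neither $q$ nor $d$.

For $0\le m<m'\le\infty$, the *parity register* $\mathsf P_{m,m'}$ is the group algebra of $\bigoplus_{2m<i\le2m'}\mathbb Z/2$. Its vector is $\delta_0$, and $A_i$ flips coordinate $i$. We abbreviate $\mathsf P_m=\mathsf P_{m,\infty}$, so that $\mathsf P_m=\mathsf P_{m,m'}\otimes\mathsf P_{m'}$. In a parity register $Z_j\delta_0=\delta_{y_j}$, and we call $y_j$ the *parity*.

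LEMMA 5. *In $\mathsf P_{m,m+u}$, where $u\le\infty$, for $2^m\le j_0\le j_1<\infty$ we have*
$$\mathbb P(y_j=0\text{ for some }j\in[j_0,j_1])\le C2^m/j_0+2j_14^{-u}.$$
*Also $q(\mathsf P_0)\ge1/C$ and $q(\mathsf P_m)\le2^{-m}$.*

PROOF. If both cycles in each of $s$ levels of the register have been crossed, then the conditional probability that $y_j=0$ is at most $4^{-s}$. By (2),
$$\mathbb P(y_j=0)\le4^{-u}+\sum_{s\ge0}4^{-s}\exp(-j2^{-m-s-1}/9)\le4^{-u}+C(2^m/j)^2.$$
The last zero in $[j_0,j_1]$ either occurs at $j_1$ or is followed by a round that changes the parity. A round changes the parity with probability at most $2^{-m}$, independently of the past. Summing gives the first assertion. The same observation gives the last. Finally, $q(\mathsf P_0)$ is the escape probability $1/\sum_{j\ge0}\mathbb P(y_j=0)$. $\square$

## 3. Entropy of the whole deck.

Let $E_n(W)$ be the span of the vectors $L_sv$ in (1). It is a direct sum of subspaces, one for each card. We first show that the high levels can be described cheaply.

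LEMMA 6. *Let $F$ be a finite-dimensional register supported on levels $\le m$. There is a function $\mathcal I_n$ of the first $n$ steps whose entropy satisfies*
$$H(\mathcal I_n)\le\sigma_mn+O_F(\sqrt n\log(n+1)),\qquad \sigma_m=C2^{-m},$$
*and which has the following property. For every register $V$ supported on levels $>m$, it determines $E_n(V)$ and the linear parts $L_n$ for $V$ and $F\otimes V$.*

PROOF. Let $\rho$ be the largest absolute value attained up to time $n$ by the exponent sum of $a$ or of $b$. Then $\mathbb E\rho=O(\sqrt n)$. Until it meets a junction, a card stays within distance $\rho$ of its start. After leaving a junction, it stays within distance $2\rho$ of that junction until it meets another.

Let $k$ be least with $2^k>10(\rho+1)$. Call a card *inner* if it starts in levels $\le k+1$. There are $O(\rho+1)$ inner cards. The record $\mathcal I_n$ consists of $\rho$, the two final exponent sums, and the following data for each inner card:

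- its final position, its holonomy in $F$, and the first and last junctions that it visits, if any;
- the directions and arcs of its successive crossings above level $m$, with one bit for each gap between these crossings (including the initial and final gaps) saying whether the card was read during that gap.

These data determine the holonomy of each inner card in $V$, both at time $n$ and at its readings.

The other cards are never read. One that starts farther than $\rho$ from every junction is displaced according to an exponent sum. One that starts within $\rho$ of a junction moves just like the corresponding inner card near $o_{2k+1}$, since both see an $a$-line crossing a $b$-line. In either case the path lies in a tree, so its endpoints determine its holonomy. Thus $\mathcal I_n$ determines what is claimed.

Since $\mathrm{GL}(F)$ is finite, all data other than the crossing lists cost $O_F((\rho+1)\log(n+1))$ bits. The lists cost $O(1)$ bits per inner card and per crossing. Each junction holds exactly one card. So at a given step, the probability that a crossing of a given cycle begins in a given direction is the conductance of that cycle. The expected number of crossings above level $m$ is therefore $O(2^{-m}n)$. $\square$

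Put $\lambda=\frac12\log|\mathbb F|$.

LEMMA 7. *Let $F$ be a finite-dimensional register supported on levels $\le m$, and let $V,V'$ be supported on levels $>m$.*

(i) *Every register $W$ satisfies $h(W)\ge\lambda q(W)$.*

(ii) $h(F\otimes V)\le\lambda\dim F\cdot q(V)+\sigma_m$.

(iii) $h(F\otimes V')\le h(F\otimes V)+\lambda\dim F\cdot d(V'\mid V)+\sigma_m$.

(iv) *Some continuous function $\hat h$ of $p$ satisfies $h(F\otimes\mathsf P_m)\le\hat h\le h(F\otimes\mathsf P_m)+2\sigma_m$.*

PROOF. Let $\kappa_u$ be the probability that $w$ is outside the span of the vectors $Z_jw$, $j\ge1$, from rounds completed within $u$ steps. Then $\kappa_u\downarrow q(W)$. Counting the lamp steps whose vector is not in the span of the later ones gives
$$r_n(W):=\mathbb E\dim E_n(W)=\tfrac12\sum_{u<n}\kappa_u,\qquad r_n(W)/n\to q(W)/2 .$$
Given everything except the $\zeta_s$, the sum (1) is uniform on $E_n(W)$. This proves (i).

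The translation part for $F\otimes V$ lies in $F\otimes E_n(V)$, which is determined by $\mathcal I_n$. This proves (ii).

For (iii), drive both walks by the same steps. The pair of translation parts lies in $F\otimes E_n(V\oplus V')$, which projects onto $F\otimes E_n(V)$. Given $\mathcal I_n$ and the first walk at time $n$, the pair is confined to a known coset of the kernel of this projection. Hence
$$H_n(F\otimes V')\le H_n(F\otimes V)+H(\mathcal I_n)+2\lambda\dim F\,\bigl(r_n(V\oplus V')-r_n(V)\bigr).$$
Divide by $n$ and let $n\to\infty$.

For (iv), let $V=\mathsf P_m$ and $W=F\otimes V$. Divide $kn$ steps into $k$ blocks of length $n$. The group increments over the blocks have joint entropy $kH_n(W)$. The $k$ records of the blocks determine all the linear parts. They also confine the contribution of block $i$ to (1) to a known subspace $F\otimes E^{(i)}$, where $\mathbb E\dim E^{(i)}=r_n(V)$ and $\sum_iE^{(i)}=E_{kn}(V)$. The position at time $kn$ gives the sum of these contributions. Therefore
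$$kH_n(W)\le H_{kn}(W)+kH(\mathcal I_n)+2\lambda\dim F\,\bigl(kr_n(V)-r_{kn}(V)\bigr).$$
Letting $k\to\infty$, we obtain
$$0\le \frac{H_n(W)}n-h(W)\le \frac{H(\mathcal I_n)}n+2\lambda\dim F\Bigl(\frac{r_n(V)}n-\frac{q(V)}2\Bigr).$$
By Lemma 5, for $j_0\ge2^m$,
$$\kappa_u-q(V)\le C2^m/j_0+\mathbb P(j_0\text{ rounds take more than }u\text{ steps}).$$
The last term is continuous in $p$ and decreases to zero, so it does so uniformly by Dini's theorem. Thus $r_n(V)/n$ converges uniformly, and we may take $\hat h=H_n(W)/n$ with $n$ large. $\square$

## 4. Resonance between two cycles.

Consider an $\mathbb F$-algebra $\mathcal A$ presented by finitely many generators of square 1, in which each pair of generators is declared either to commute or to anticommute. Any pattern of declarations is allowed. The algebra is a twisted group algebra of an elementary abelian 2-group, and the ordered products of distinct generators form a basis. In particular, $\mathcal A$ is a free module over the subalgebra generated by any subset of the generators.

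For $\Delta\in\mathcal A$ with $\Delta^2=1$, define the invertible element
$$t^\Delta=t\,\frac{1+\Delta}2+t^{-1}\,\frac{1-\Delta}2\ \in\mathcal A[t,t^{-1}].$$
Fix positive integers $K$ and $\nu$, and put $n=\nu^2$. Let
$$U=\bigoplus_{0\le e<K\nu}\mathcal At^e,\qquad U^+=\bigoplus_{-\nu\le e<(K+1)\nu}\mathcal At^e.$$

LEMMA 8. *Let $\Delta_1,\dots,\Delta_I$ be distinct generators, each multiplied by a sign, and put $c_i=t^{\Delta_1}\cdots t^{\Delta_i}$.*

(i) *If the $\Delta_i$ commute, then*
$$\dim\sum_{0\le i\le I}c_iU^+\le\Bigl(3+\frac{4\sqrt I}{K\nu}\Bigr)\dim U.$$

(ii) *Suppose that $\Delta_i$ and $\Delta_j$ anticommute exactly when $|i-j|=n$, that $I\ge(K+2)n$ is a multiple of $n$, and that $\nu\ge C$. Then*
$$\dim\Bigl(U\cap\sum_{(K+2)n\le i\le I}c_iU^+\Bigr)\le\frac78\dim U.$$

PROOF. In case (i), $\mathcal A$ splits into $2^I$ joint eigenspaces of equal dimension. On each of them $c_i$ acts as $t^{S_i}$, where $S_i$ is the sum of the first $i$ eigenvalues. The average over eigenspaces of $\max_iS_i-\min_iS_i$ is at most $4\sqrt I$, by Doob's inequality for simple random walk. This gives (i).

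For (ii), first consider the generators with indices in one residue class modulo $n$. Call them $\eta_1,\dots,\eta_M$, where $M=I/n$, and let $\mathcal A'$ be the algebra that they generate, acting on itself from the left. Put
$$b_k=t^{\eta_1}\cdots t^{\eta_k},\qquad Q_k=(1-\eta_k)/2.$$
Since consecutive $\eta$'s anticommute, each $Q_k$ has rank $\frac12\dim\mathcal A'$, and $Q_{k+1}Q_kQ_{k+1}=Q_{k+1}/2$. So right multiplication by $Q_k$ is injective on the row space of $Q_{k+1}$. Consequently $Q_M\cdots Q_1$ has rank $\frac12\dim\mathcal A'$.

For a constant row vector $\psi$, put $\phi=t^{-M}\psi\,b_M^{-1}$. The entries of $\phi$ lie in $\mathbb F[t^{-1}]$, its constant term is $\psi Q_M\cdots Q_1$, and
$$\deg(\phi b_k)=\deg\bigl(t^{-M}\psi\,t^{-\eta_M}\cdots t^{-\eta_{k+1}}\bigr)\le-k\qquad(0\le k\le M).$$
Choose $\frac12\dim\mathcal A'$ such rows with independent constant terms, and give them the sign $s=-1$. Complete their constant terms to a basis by adding constant rows, and give these the sign $s=+1$. Every chosen row then satisfies $\deg(\phi b_k)\le sk$.

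Different residue classes commute. As a module, $\mathcal A$ is therefore a direct sum of copies of the tensor product of the $n$ algebras $\mathcal A'$. In each copy take all tensor products of the chosen rows. We obtain rows $\phi$ over $\mathbb F[t^{-1}]$ whose constant terms form a basis of the dual of $\mathcal A$. Their sign sequences $(s_1,\dots,s_n)$ are equidistributed. With $S_r=s_1+\dots+s_r$, we have
$$\deg(\phi c_{kn+r})\le kS_n+S_r\qquad(0\le r<n).$$

Call $\phi$ *good* if $S_n\le-\nu$ and $\max_rS_r\le\nu$. By the reflection principle, the proportion of good rows is at least $\mathbb P(S_n\le-\nu)-\mathbb P(S_n\ge3\nu)$. This tends to $0.157\ldots$, so it exceeds $1/8$ for large $\nu$.

If $\phi$ is good and $i\ge(K+2)n$, then $\deg(\phi c_i)\le-(K+1)\nu$. Thus $\phi(z)$ has negative degree for every $z$ in the sum in (ii). If such a $z$ is also a nonzero element of $U$, then its degree is nonnegative, so its leading coefficient is killed by the constant term of every good row. For each of the $K\nu$ possible degrees, the leading coefficients therefore lie in a space of dimension at most $\frac78\dim\mathcal A$. This proves (ii). $\square$

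We next show that the laps of a card reveal $p$. Let $Y_i$ be the random walk on the free group $\langle x,y\rangle$ that takes each of $x^{\pm1}$ with probability $\alpha$, takes each of $y^{\pm1}$ with probability $\beta$, and otherwise stays put. Assume that $|Y_0|\le1$. Let $\gamma_0=1,\gamma_1,\dots$ be the geodesic ray to its limit point.

LEMMA 9. *There is a continuous, strictly increasing function $\theta$ on $[0,1]$ with the following property. For fixed $A$ and $\delta>0$, with probability tending to 1 as $n\to\infty$:*

(a) *$|Y_i|\ge i/7$ for all $i\ge n$;*

(b) *every $Y_i$ with $i\le An$ is within distance $\sqrt n-2$ of the ray;*

(c) *among any $n+1$ consecutive edges within the first $An$ edges of the ray, the proportion labeled $x^{\pm1}$ is within $\delta$ of $\theta(p)$.*

PROOF. The length $|Y_i|$ increases with probability at least $1/3$ and decreases with probability at most $1/6$. This gives (a). It also shows that $2^{-|Y_i|}$ is a supermartingale. So after time $i$, the length ever drops by $d$ with probability at most $2^{-d}$, and a union bound gives (b).

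For (c) we may assume that $Y_0=1$, since this changes the limit word by at most one letter. We use the description of the limit word due to Dynkin and Malyutov [8]. Let $\omega_s$ be the probability that its first letter is $s$. Then $\omega_s=\omega_{s^{-1}}$ and $\omega_x+\omega_y=1/2$, and the probability of ever hitting $s$ is $\omega_s/(1-\omega_s)$. The letters form a Markov chain with transition probabilities $\omega_{s'}/(1-\omega_s)$ for $s'\ne s^{-1}$. Its stationary distribution is proportional to $\omega_s(1-\omega_s)$.

Conditioning on the first step shows that the step probability of $s$ is proportional to $\omega_s(1-\omega_s)/(1-2\omega_s)$, which is increasing in $\omega_s$. Hence $\omega_x$ is continuous and strictly increasing in $p$, and stays in a compact subinterval of $(0,1/2)$. The stationary frequency
$$\theta(p)=\frac{\omega_x(1-\omega_x)}{\omega_x(1-\omega_x)+\omega_y(1-\omega_y)}$$
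is then also continuous and strictly increasing. The two-step transition probabilities of the chain are bounded below. Each window therefore violates (c) with exponentially small probability, and a union bound finishes the proof. $\square$

A representation of $\langle x,y\rangle$ is *placed on level $k$* by taking $A_{2k-1}=x$ and $A_{2k}=y$, with all other $A_i$ trivial.

PROPOSITION 10. *For each $\varepsilon\in(0,1)$ there is a constant $C_0(\varepsilon)$ with the following property. Let $\mathcal S_0,\mathcal S_1\subset[0,1]$ be disjoint closed sets, let $K$ be a power of 2, and let $\Lambda\ge K$ be an integer. Then there are a finite-dimensional representation $D$ of $\langle x,y\rangle$, a nonzero subspace $U\subset D$ and a power of two $\tau$, such that for every $k$, when $D$ is placed on level $k$ and $J=\tau2^k$:*

(i) *if $p\in\mathcal S_0$, then with probability at least $1-\varepsilon$,*
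$$\dim\sum_{j\le KJ}Z_jU\le C_0\dim U;$$

(ii) *if $p\in\mathcal S_1$, then with probability at least $1-\varepsilon$,*
$$\dim\Bigl(U\cap\sum_{J\le j\le\Lambda J}Z_jU\Bigr)\le\varepsilon\dim U.$$

It matters that $C_0$ does not depend on $K$, and that $D$ does not depend on $k$.

PROOF. Choose $\delta>0$ so that $\theta(\mathcal S_0)$ and $\theta(\mathcal S_1)$ are more than $2\delta$ apart. Let $\nu$ be a large power of 2. Put $n=\nu^2$ and $\tau=1024Kn$, and let $I$ be the least multiple of $n$ that is at least $5\Lambda\tau/\varepsilon$. Since free groups are residually finite, $\langle x,y\rangle$ has a finite quotient whose Cayley graph has girth greater than $2I+2$.

Let $\mathcal A$ have one generator $\Delta_e$ for each undirected edge $e$ of this graph. Declare $\Delta_e$ and $\Delta_{e'}$ to anticommute if $e$ and $e'$ are the end edges of a nonbacktracking path of $n+1$ edges in which the proportion of $x$-edges is within $\delta$ of $\theta(\mathcal S_1)$. All other pairs commute. Left translation by a group element $g$ preserves this rule, so it induces an automorphism $\pi_g$ of $\mathcal A$.

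For $s\in\{x,y\}$, let $e(s)$ be the edge from $1$ to $s$, and let $s$ act on $\mathcal A[t,t^{-1}]$ by
$$z\mapsto t^{\Delta_{e(s)}}\pi_s(z).$$
If the ray $\gamma$ projects to the edges $e_1,e_2,\dots$, then $\gamma_i$ acts as $c_i\pi_{\gamma_i}$, where $c_i$ is as in Lemma 8 with $\Delta_j=\pm\Delta_{e_j}$. Each of $x^{\pm1},y^{\pm1}$ changes degrees by at most 1. So, with $U$ and $U^+$ as in Lemma 8,
$$gU\subset c_iU^+\qquad\text{whenever }g\text{ is within distance }\nu\text{ of }\gamma_i. \tag{4}$$

By the girth assumption, $e_1,\dots,e_I$ are distinct, and a nonbacktracking path of $n+1$ edges with both end edges among them must follow the ray. Suppose that the conclusions of Lemma 9 hold with $A=I/n$. If $p\in\mathcal S_0$, then $\Delta_1,\dots,\Delta_I$ commute. If $p\in\mathcal S_1$, they have exactly the pattern of Lemma 8(ii).

Now observe the holonomy of the card each time it completes a crossing into the middle junction $o_{2k-1}$. Between two such times it crosses one cycle of level $k$ out and back. It chooses the cycle with probabilities $4\alpha$ and $4\beta$, and it chooses the two arcs independently. The observed holonomy is therefore the walk $Y$.

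Let $N_j$ be the number of crossings away from $o_{2k-1}$ in the first $j$ rounds. As an element of the free group, $Z_j$ is within distance 2 of $Y_{N_j}$. We have
$$\mathbb EN_j=2j(2\alpha+2\beta)2^{-k}=j2^{-k},$$
and by (2), $N_j$ dominates a binomial variable with parameters $j$ and $2^{-k}/9$. For large $\nu$, uniformly in $k$, it follows that with probability at least $1-\varepsilon$ the conclusions of Lemma 9 hold and
$$N_J\ge\tau/20,\qquad N_{KJ}\le4K\tau/\varepsilon,\qquad N_{\Lambda J}\le4\Lambda\tau/\varepsilon.$$

On this event, each $Z_j$ with $j\le\Lambda J$ is within distance $\nu$ of some $\gamma_i$ with $|Y_{N_j}|-\nu\le i\le N_j+1\le I$. If $j\le KJ$, then $i\le5K\tau/\varepsilon$. If $j\ge J$, then $i\ge\tau/140-\nu\ge(K+2)n$. By (4) and Lemma 8, we obtain the inequality in (i) with $303/\sqrt\varepsilon$ in place of $C_0$, and the inequality in (ii) with $7/8$ in place of $\varepsilon$.

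All these subspaces lie in a bounded range of degrees. Reducing modulo $t^P-1$ for a large $P$ makes the representation finite-dimensional without affecting them. Finally, choose $s$ with $(7/8)^s\le\varepsilon$, and replace the representation and $U$ by their $s$th tensor powers. We have $\sum_j(Z_jU)^{\otimes s}\subset(\sum_jZ_jU)^{\otimes s}$, and $U^{\otimes s}\cap B^{\otimes s}=(U\cap B)^{\otimes s}$ for any subspace $B$. This gives both assertions, with $C_0=(303/\sqrt\varepsilon)^s$. $\square$

## 5. Gates.

Proposition 10 concerns a subspace, whereas a register has a single vector. We now use faster cycles to spread a single vector over that subspace.

PROPOSITION 11. *Let $m\ge0$ and $\eta>0$, and let $\mathcal S_0,\mathcal S_1\subset[0,1]$ be disjoint closed sets. For every sufficiently large $m^+$ there is a finite-dimensional register $F$, supported on levels in $(m,m^+]$, such that $T=F\otimes\mathsf P_{m^+}$ satisfies:*

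(i) *$q(T)\le\eta$ for $p\in\mathcal S_0$;*

(ii) *$d(T\mid\mathsf P_m)\le\eta$ for all $p$;*

(iii) *$d(\mathsf P_m\mid T)\le\eta$ for $p\in\mathcal S_1$.*

PROOF. Let $\varepsilon\le\min(\eta/6,1/2)$ be a power of $1/2$. Take a power of two $K\ge4C_0(\varepsilon)/\varepsilon^2$, and an integer $\Lambda\ge CK/\varepsilon^2$, where $C\ge1$ is the constant of Lemma 5. Proposition 10 supplies $D$, $U$ and $\tau$. Fix $r\ge1$ with $2^r\ge\dim U$.

These choices now stay fixed, and $o(1)$ refers to $k\to\infty$. Put $J=\tau2^k$, and define $m^+$ by $2^{m^+}=KJ/\varepsilon$. Then $m^+-k$ is a positive constant. Let $u$ be the least integer for which
$$E=U\otimes(\mathbb F^2)^{\otimes r}\otimes\mathsf P_{m,m+u}$$
has dimension at least $J/\varepsilon$. For large $k$ we have $\dim E\le4J/\varepsilon$, $u=k/2+O(1)$ and $m+u+r<k$. Define
$$F=D\otimes(\mathbb F^2)^{\otimes r}\otimes\mathsf P_{m,m+u}.$$
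Here $D$ is placed on level $k$, and the two cycles of level $m+u+i$ act on the $i$th copy of $\mathbb F^2$ by
$$\begin{pmatrix}0&1\\1&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
The vector of $F$ is $w=\sum_iz_i\otimes z_i'\otimes\delta_0$, where the $z_i$ are a basis of $U$ and the $z_i'$ are linearly independent.

The operators on levels in $(m,m+u+r]$ are involutions that commute up to sign. Up to sign, their products are operators $R^\xi$ indexed by $\xi\in(\mathbb Z/2)^{2(u+r)}$. Products of the displayed matrices span all operators on $(\mathbb F^2)^{\otimes r}$, so the vectors $R^\xi w$ span $E$. For uniform $\xi$ and any fixed subspace $B\subset F$, we claim that
$$\mathbb P(R^\xi w\in B)\le\frac{\dim(B\cap E)}{\dim E}. \tag{5}$$
Indeed, choose indices $\xi_i$ for which the $R^{\xi_i}w$ form a basis of $E$. For every $\xi$ the vectors $R^{\xi+\xi_i}w$ again form a basis, so at most $\dim(B\cap E)$ of them lie in $B$. Averaging over $\xi$ gives (5).

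*Proof of* (i). By (2), with probability at least $1-\varepsilon$ the first $KJ$ rounds contain no crossing above level $m^+$. If the event in Proposition 10(i) also occurs, then the vectors of $T$ from these rounds span a space of dimension at most
$$C_0\dim E\le4C_0J/\varepsilon\le\varepsilon KJ.$$
By (3), $q(T)\le3\varepsilon$.

*Proof of* (ii). Let $j_0=\lceil C2^m/\varepsilon\rceil$, and let $\mathcal N$ be the event that the parity in $\mathsf P_m$ is nonzero for $1\le j\le j_0$. Lemma 5 gives $\mathbb P(\mathcal N)\le q(\mathsf P_m)+\varepsilon$. With probability $1-o(1)$, the first $j_0$ rounds contain no crossing above level $m+u$. In that case a return of the parity to zero also restores the vector of $T$. Thus
$$q(T\oplus\mathsf P_m)\le\mathbb P(\mathcal N)+o(1), \tag{6}$$
and (ii) follows.

*Proof of* (iii). Let $p\in\mathcal S_1$ and $j_1=\lceil2^{3k/4}\rceil$. We first show that, in $F$,
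$$\mathbb P\bigl(w\in\operatorname{span}\{Z_jw:j_1\le j\le\Lambda J\}\bigr)\le3\varepsilon+o(1). \tag{7}$$
By (2), with probability $1-o(1)$ every cycle up to level $m+u+r$ is crossed during the first $j_1$ rounds. Condition on the sequence of junctions and readings. Condition also on all arcs, except those used up to level $m+u+r$ during the first $j_1$ rounds. When all these cycles have been crossed, the unrevealed arcs contribute a factor $\pm R^\xi$ with $\xi$ uniform.

The span in (7) is then $R^\xi B$, where $B$ is determined by the conditioning. So is the event in Proposition 10(ii). The rounds before $J$ contribute at most $J$ dimensions to $B$, and the remaining rounds contribute a subspace of
$$\Bigl(\sum_{J\le j\le\Lambda J}Z_jU\Bigr)\otimes(\mathbb F^2)^{\otimes r}\otimes\mathsf P_{m,m+u}.$$
On the event in Proposition 10(ii), therefore,
$$\dim(B\cap E)\le J+\varepsilon\dim E\le2\varepsilon\dim E.$$
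Since $(R^\xi)^2=\pm1$, (5) now gives (7).

Lemma 5 supplies two more events. The parity in $\mathsf P_{m,m+u}$ is nonzero throughout $[j_0,j_1]$ with probability at least $1-\varepsilon-o(1)$, because $j_14^{-u}\to0$. The parity in $\mathsf P_{m^+}$ is nonzero for all $j\ge\Lambda J$ with probability at least $1-\varepsilon$. Hence, with probability at least $\mathbb P(\mathcal N)-5\varepsilon-o(1)$, all of the following hold:

- the parity in $\mathsf P_{m,m+u}$ is nonzero for $1\le j\le j_1$;
- some functional $\phi$ on $F$ has $\phi(w)=1$ and $\phi(Z_jw)=0$ for $j_1\le j\le\Lambda J$;
- the parity in $\mathsf P_{m^+}$ is nonzero for $j\ge\Lambda J$.

The space $F$ is graded by the parity in $\mathsf P_{m,m+u}$, and each $Z_jw$ is homogeneous. Compose $\phi$ with the projection onto parity zero. The result equals 1 on $w$ and kills $Z_jw$ for all $1\le j\le\Lambda J$. Tensoring it with the coefficient of $\delta_0$ in $\mathsf P_{m^+}$ gives a functional on $T$ that equals 1 on the initial vector and kills every later vector. So $q(T)\ge\mathbb P(\mathcal N)-5\varepsilon-o(1)$. Together with (6), this proves (iii). $\square$

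## 6. Prescribing the entropy.

We now use many gates at once to lower the entropy to a given continuous function, without changing any short relations. We have no formula for the entropy, but an intermediate value argument makes one unnecessary.

PROPOSITION 12. *Let $F$ be a finite-dimensional register supported on levels $\le m$, and let $g$ be continuous, with $0\le g\le h(F\otimes\mathsf P_m)$ on $[0,1]$. Given $\varepsilon>0$ and $n$, there are $m^+>m$ and a finite-dimensional register $F^+$ supported on levels $\le m^+$ such that*
$$|h(F^+\otimes\mathsf P_{m^+})-g|\le\varepsilon\qquad\text{on }[0,1],$$
*and such that $G(F^+\otimes\mathsf P_{m^+})$ and $G(F\otimes\mathsf P_m)$ have the same relations of length at most $n$.*

PROOF. Put $\delta=\varepsilon/7$. By moving finitely many levels of the parity register into $F$, we may assume that $2^m>n$ and $\sigma_m\le\delta$. Then choose $m'>m$ with $\lambda\dim F\cdot2^{-m'}\le\delta$.

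Since the characteristic is odd, $\mathsf P_{m,m'}$ is a direct sum of one-dimensional registers $\chi_1,\dots,\chi_N$. Put
$$V_i=(\chi_1\oplus\dots\oplus\chi_i)\otimes\mathsf P_{m'},\qquad h_i=h(F\otimes V_i).$$
Dropping a direct summand gives a quotient group, so $h_i$ is nondecreasing in $i$. Since $q(\mathsf P_{m'})\le2^{-m'}$, parts (ii) and (iii) of Lemma 7 give
$$h_1\le2\delta,\qquad h_{i+1}\le h_i+2\delta. \tag{8}$$
Also $h_N=h(F\otimes\mathsf P_m)\ge g$. By Lemma 7(iv), applied at level $m'$, there are continuous functions $\hat h_i$ with $h_i\le\hat h_i\le h_i+2\delta$.

Choose $\eta>0$ with $\lambda\dim F\cdot N\eta\le\delta$. For each $i$, apply Proposition 11 with $m'$ in place of $m$, and with
$$\mathcal S_1^{(i)}=\{p:\hat h_i\le g+4\delta\},\qquad \mathcal S_0^{(i)}=\{p:\hat h_i\ge g+5\delta\}.$$
This gives gates $T_i=F_i\otimes\mathsf P_{m^+}$ with a common value of $m^+$. Define
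$$V'=\bigoplus_i\chi_i\otimes T_i,\qquad F^+=F\otimes\bigoplus_i(\chi_i\otimes F_i).$$
Then $F^+\otimes\mathsf P_{m^+}=F\otimes V'$, and the assertion about relations follows from Lemma 4.

Fix $p$, and let $i_0$ be the least index with $h_{i_0}\ge g$. By (8), $h_i\le g+2\delta$ for all $i\le i_0$, so $p\in\mathcal S_1^{(i)}$ for these $i$. Therefore
$$d(V_{i_0}\mid V')\le\sum_{i\le i_0}d(\mathsf P_{m'}\mid T_i)\le N\eta.$$
Lemma 7(iii) gives $h(F\otimes V')\ge h_{i_0}-2\delta\ge g-2\delta$.

Next let $i_1\ge i_0$ be the largest index with $p\notin\mathcal S_0^{(i_1)}$. Then $h_{i_1}\le g+5\delta$, and
$$d(V'\mid V_{i_1})\le\sum_{i\le i_1}d(T_i\mid\mathsf P_{m'})+\sum_{i>i_1}q(T_i)\le N\eta.$$
Lemma 7(iii) gives $h(F\otimes V')\le g+7\delta$. $\square$

PROOF OF THEOREM 3. Since $f$ is upper semicontinuous, the continuous functions
$$f_k(p)=\max_{p'}\bigl(f(p')-k|p-p'|\bigr)$$
decrease pointwise to $f$. Let $G_0=G(\mathsf P_0)$. By Lemmas 5 and 7(i), the hypothesis on $|\mathbb F|$ ensures that $h(G_0,p)\ge\max f+2$.

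We construct groups $G_1,G_2,\dots$ successively by Proposition 12, taking $g=f_k+3\cdot2^{-k}$ and $\varepsilon=2^{-k}$ at stage $k$. They satisfy
$$f_k+2\cdot2^{-k}\le h(G_k,\cdot)\le f_k+4\cdot2^{-k}.$$
The lower bound shows that the next application of the proposition is allowed.

Once $G_k$ has been constructed, we choose $n_k$ as follows. Along powers of two, the continuous functions $H_n(G_k,p)/n$ decrease to $h(G_k,p)$. By compactness there is $n_k>n_{k-1}$ (with $n_0=1$) such that
$$H_{n_k}(G_k,p)/n_k<f_k(p)+5\cdot2^{-k}\qquad\text{for all }p. \tag{9}$$
At the next stage we preserve all relations of length at most $2n_k$.

Every word is then either eventually trivial or eventually nontrivial in the groups $G_k$. The eventually trivial words form a normal subgroup of $\Phi$. Let $G$ be the quotient. Since $H_n$ depends only on the relations of length at most $2n$, we have $H_n(G,p)=H_n(G_k,p)$ whenever $n\le n_k$.

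For any $n$, choosing $k$ with $n_k\ge n$ gives
$$H_n(G,p)/n\ge h(G_k,p)\ge f(p),$$
so $h(G,p)\ge f(p)$. On the other hand, (9) gives $h(G,p)\le f_k(p)+5\cdot2^{-k}$ for every $k$. Hence $h(G,p)=f(p)$. $\square$

## 7. Open problems.

1. We have treated segments of measures, and our generating set grows with $\max f$. Fix instead a free group of finite rank, and a compact set of symmetric nearest-neighbor measures of full support. Is every nonnegative upper semicontinuous function lying strictly below the entropy of the free group realized by a quotient?
2. Which functions of $p$ occur as the speed of the walk in the word metric?
3. Our groups are limits of constructions at infinitely many scales. Can a finitely presented group be Liouville at exactly the irrational parameters?
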